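# A first-order phase transition for hard, nearly spherical convex particles

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every sufficiently high dimension there is a convex body, as close to a Euclidean ball as we wish, whose gas of non-overlapping translates has a first-order phase transition. The proof starts from the Stein comparison of Stucki and Schuhmacher between Gibbs and Poisson generating functionals.

## 1. Introduction

Let $K\subset\mathbb R^d$ be an origin-symmetric convex body, and normalise Lebesgue measure so that $\operatorname{vol}K=1$. A configuration is *admissible* if $x-x'\notin K$ for any two of its points, that is, if the translates of $K/2$ centred at them are disjoint. This is the hard-sphere model for the norm with unit ball $K$. Its partition function and pressure are
$$Z_\Lambda(z)=\sum_{N\ge0}\frac{z^N}{N!}\operatorname{vol}\{\text{admissible }(x_1,\dots,x_N)\in\Lambda^N\},\qquad p(z)=\lim_{\Lambda\uparrow\mathbb R^d}\frac{\log Z_\Lambda(z)}{\operatorname{vol}\Lambda}.$$
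The limit is the same along cubes and tori, and is convex in $\log z$. Its one-sided derivatives $p'_\pm$ with respect to $\log z$ are intensities of stationary Gibbs measures.

**Theorem 1.** For every $\eta>0$ there are $z_c,c_0>0$ such that the following holds for all sufficiently large $d$. There are a symmetric convex body $K$ with $B_2^d\subset K\subset(1+\eta)B_2^d$ and an activity $z_*=z_c+o(1)$ such that
$$p'_+(z_*)-p'_-(z_*)\ge c_0 .$$
In particular, at $z_*$ there are two stationary Gibbs measures with different densities.

**Previous results.** It is a long-standing problem to show that exclusion alone causes a phase transition for identical particles in the continuum. Transitions have been proved in the following settings.

- Several species or orientations: Ruelle [2], Georgii–Häggström [3], and Disertori–Giuliani–Jauslin [4].
- Attractive or many-body forces: Lebowitz–Mazel–Presutti [5], He–Jauslin–Lebowitz–Peled [6], and Dereudre–Renaud-Chan [7].
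- Non-convex interlocking particles: Bowen–Lyons–Radin–Winkler [8].
- Hard discs in the hyperbolic plane: Bowen–Michelen–Perkins [9]. That proof relies on non-amenability and does not apply to $\mathbb R^d$.

To my knowledge, no transition was known for translates of one convex body in $\mathbb R^d$, or for any translation-invariant, purely repulsive pair potential between unmarked points. Theorem 1 gives one. It does not cover the exact Euclidean ball, which remains open; see [10] for the best uniqueness results there.

**Method.** Stucki and Schuhmacher [1] write the intensity of a repulsive Gibbs process as a generating functional, which for a hard core is a void probability. They compare it with its Poisson value using the Georgii–Nguyen–Zessin (GNZ) equation and an explicit solution of the Stein equation. The error is linear in the deviation of the conditional intensity from the Poisson one.

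We make this comparison conditionally on a very sparse thinning of the process. In high dimension the error is then exponentially small, even on random regions (Section 4). This reduces local free energies to a mean-field functional, and we choose $K$ so that the functional has two phases (Sections 2 and 3).

An approximate free energy does not imply a transition in any fixed dimension. We therefore exclude large interfaces by splicing independent copies of the gas (Sections 5–7).

Several other ideas are borrowed. Revealing a small sample and comparing with a greedy process is used for leading-order hypergraph free energies by Jenssen–Perkins–Potukuchi–Simkin [11]; see also Kwan–Pham [12]. The concentration argument follows Chatterjee [13]. The splicing is a version of Matheron's dead-leaves construction, and interfaces are selected by the $L^1$–total variation functional [14]. Mean-field ordering of high-dimensional hard bodies was predicted by Kirkpatrick [15].

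**Conventions.** Constants $c,C>0$ depend only on $\eta$, and $d$ is large. The symbol $\delta$ denotes a bound of the form $e^{-cd}$ and may change from line to line. We use two scales,
$$b=2\pi\lceil \exp(d^{5/6})\rceil,\qquad L=\lceil\exp(d^{9/10})\rceil .$$
Thus fixed powers of $b$ and $L$ can be absorbed into $\delta$. Shannon entropy is denoted by $H$.

## 2. A mean-field problem with two phases

Write $\langle\cdot\rangle$ for the average on $\mathbb R/2\pi\mathbb Z$, and let $\hat m_j=\langle me^{-ij\theta}\rangle$. Convolution on the circle uses this average. For $m\ge0$ put
$$J(\theta)=1-2\varepsilon_1\cos\theta-2\varepsilon_2\cos2\theta,\qquad F(m)=\big\langle m\log(m/z_c)-m+\tfrac12m\,(J*m)\big\rangle .$$

**Lemma 2.** There are arbitrarily small $\varepsilon_1,\varepsilon_2>0$, and a corresponding $z_c$, for which the set $\mathcal G$ of minimisers of $F$ consists of a constant $m_0=a_0$ and the rotations of one function $m_1$ of mean $a_1>a_0$. Every $m\in\mathcal G$ satisfies $m=z_ce^{-J*m}$.

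*Proof.* For $w\ge0$ let
$$S(w)=\langle w\log w-w+1\rangle,\qquad N_\lambda(w)=\lambda_1|\hat w_1|^2+\lambda_2|\hat w_2|^2-\tfrac12\lambda_0(\hat w_0-1)^2 .$$
On the cone $\lambda_1,\lambda_2>0$, $\lambda_0>2(\lambda_1+\lambda_2)$, define $\beta(\lambda)=\sup_{w\ne1}N_\lambda(w)/S(w)$.

The condition $N_\lambda(w)>0$ bounds $\hat w_0$. If $S(w)\to0$, then $w\to1$ in $L^1$. Apply $S(w)\ge\langle hw-e^h+1\rangle$ with $h$ the projection of $w-1$ onto degrees at most 2. This gives $S(w)\ge(1-o(1))(|\hat w_1|^2+|\hat w_2|^2)$. Hence $\beta$ is finite, convex and homogeneous. By weak $L^1$ compactness and lower semicontinuity of $S$, the supremum is attained whenever $\beta>\max(\lambda_1,\lambda_2)$.

This inequality holds at $(\lambda_0,1,1)$, since $w=1+t(\cos\theta+\cos2\theta)$ has $N_\lambda=t^2/2$ and $S=t^2/2-t^3/8+O(t^4)$. Take $\lambda_0$ large, move to a nearby point where $\beta$ is differentiable, and rescale so that $\beta=1$. Set $a_0=\lambda_0$, $\varepsilon_j=\lambda_j/\lambda_0$ and $z_c=a_0e^{a_0}$. Then
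$$F(a_0w)-F(a_0)=a_0\big(S(w)-N_\lambda(w)\big)\ge0 .$$
So the minimisers of $F$ come from $w=1$ and from the maximisers of the ratio. The stated equation is their Euler–Lagrange equation.

Let $w$ be a maximiser and put $D=\hat w_0-1$. Stationarity under $w\mapsto tw$ gives $S(w)=(1+\lambda_0)D$, so $D>0$. Also
$$\nabla\beta=\big(-\tfrac12D^2,\ |\hat w_1|^2,\ |\hat w_2|^2\big)/S(w).$$
Thus $D$, $|\hat w_1|$ and $|\hat w_2|$ are the same for all maximisers.

Finally, write $-|\hat w_j|^2=\min_{c_j}(|c_j|^2-2\operatorname{Re}\bar c_j\hat w_j)$ and minimise first over $w$ of fixed mean. This shows that $(\hat w_1,\hat w_2)$ maximises
$$\big\langle\exp\big(2\operatorname{Re}(\lambda_1c_1e^{i\theta}+\lambda_2c_2e^{2i\theta})\big)\big\rangle$$
among pairs $(c_1,c_2)$ with the same moduli. The power series in $c_j,\bar c_j$ has nonnegative coefficients, and that of $c_1^2\bar c_2$ is positive. So after a rotation $\hat w_1,\hat w_2\ge0$, and the Euler–Lagrange equation determines $w$. ∎

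Let $F_*=\min F$. We call $m_0$ the ground state of *type* 0, and the rotations of $m_1$ the ground states of type 1.

## 3. The body and its local free energy

Let $n=d-1$ and $\eta<1/2$. Let $g$ be the convolution of the triangular density on $[-2\pi,2\pi]$ with the probability density proportional to $(1-u^2/n)_+^{(1-\eta)n/4}$. A variable with density $g$ is uniform modulo $2\pi$. Put
$$G=g*g,\qquad k=GJ,\qquad r(u)=\sqrt{2n}\,k(u)^{1/n},$$
$$K=\{(u,y)\in\operatorname{supp}k\times\mathbb R^n:\ |y|\le r(u)\}.$$
The first coordinate of a uniform point of $K$ has density $k$. The body lies in the ball of radius $d$, and its ordinary volume is at most $C^d$.

**Lemma 3.** If $\varepsilon_1,\varepsilon_2$ are small in terms of $\eta$, then $K$ is convex. Its Banach–Mazur distance to the ball tends to 1 as $d\to\infty$ and then $\eta\to0$. In the normalised measure,
$$\kappa:=\sup_{j\ge3}1_K^{*j}(0)\le\delta .$$

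*Proof.* We use two standard facts about densities on the line. Strong log-concavity is preserved by convolution, with the reciprocal constants adding. If $f^{1/\alpha}$ and $h^{1/\beta}$ are concave on their supports, then so is $(f*h)^{1/(\alpha+\beta+1)}$ (Borell–Brascamp–Lieb).

For $V=-\log G$ these give $V''\ge c_1$, with $c_1>0$ absolute, and $V'^2\le(1-\eta/2)nV''$. Put $W=-\log J$ and assume $|W'|,|W''|\le c_1\eta/8$. For large $n$,
$$(V'+W')^2\le(1-\eta/4)nV''+C\le n(V''+W'').$$
This is concavity of $k^{1/n}$.

Laplace's method gives $k(\sqrt n\,u)^{1/n}\to(1-u^2/4)_+^{(1-\eta)/2}$. So a linear image of $K$ approaches $\{|y|\le(1-u^2)^{(1-\eta)/2}\}$, which proves the second claim.

We have $k\le1$, and $\int_{\{k<t^n\}}k\le C\sqrt n\,t^n$ for $t<1$. So, except with probability $\delta$, the $y$-components of three independent uniform points of $K$ have lengths at least $0.95\sqrt{2n}$ and pairwise cosines at most $0.01$ in absolute value. The sum of two or three such points is then outside $K$. This bounds the cases $j=3,4$. For $j>4$ we have $1_K^{*j}(0)\le\sup1_K^{*4}=1_K^{*4}(0)$. ∎

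Linear maps preserve the normalised model, so it suffices to prove the transition for this $K$.

We work on the torus $\mathbb T=(\mathbb R/Mb\mathbb Z)^d$, with bounds uniform in large $M$. The bound on $\kappa$ holds there by the same proof. Write $Kf(x)=\int_{x+K}f$, which is a symmetric Markov operator. Functions on the circle are regarded as functions of $x_1$, and for them $Km=J*m$.

Assume $z\in[z_c/2,2z_c]$. A *profile* is a measurable function $\rho:\mathbb T\to[\frac12z_ce^{-2z_c},2z_c]$. Its free energy density is
$$f_z[\rho]=\rho\log(\rho/z)-\rho+\tfrac12\rho K\rho .$$

Let $\nu$ be the law of $W=(S,Y)$, where $S$ has density $g$, the vector $Y\in\mathbb R^n$ is independent and rotation invariant, and $|Y|-\sqrt n$ has density proportional to $(1-t^2)_+^2$. Let $\nu_X$ be the law of $X+W$, and let $\|\cdot\|_X$ be the norm of $L^2(\nu_X)$.

We have $|W|\le d$ and $\mathbb E|W_i|\le C$ for every coordinate. The Fisher information of $\nu$ in each direction is also bounded. Indeed, $g$ has bounded Fisher information, and the radial score of $Y$ has second moment $O(n)$, shared equally among $n$ directions. Therefore
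$$\Big|\nabla_X\!\int f\,d\nu_X\Big|\le C\|f\|_X. \tag{1}$$
Put $D_X(\rho)=\min_{m\in\mathcal G}\|\rho-m\|_X$.

**Lemma 4.** There is a translation-covariant density $e[\rho](X)$, depending only on $\rho$ within distance $d$ of $X$, such that
$$\int e[\rho]=\int\big(f_{z_c}[\rho]-F_*\big),\qquad cD_X(\rho)^C\le e[\rho](X)\le CD_X(\rho)^2 .$$

*Proof.* Take independent $S,S'$ with density $g$, and independent radii $A,A'$ distributed as $|Y|$. Let $R$ be the length of a uniform point of the $n$-ball of radius $r(S-S')$. If $R<2$, replace $A'$ by $A$. Choose $(Y,Y')$ rotation-invariantly with $|Y|=A$, $|Y'|=A'$ and $|Y-Y'|=R$.

Both $W=(S,Y)$ and $W'=(S',Y')$ have law $\nu$. Weighted by $J(S-S')$, the difference $W-W'$ is uniform on $K$. So the integral identity holds for
$$e[\rho](X)=\int\big(\rho\log(\rho/z_c)-\rho\big)d\nu_X+\tfrac12\mathbb E\big[J(S-S')\rho(X+W)\rho(X+W')\big]-F_* .$$

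Let $\mathcal B(f,f')$ be $\mathbb E[J(S-S')f(X+W)f'(X+W')]$ minus the same expression with $Y'$ resampled independently. It vanishes if either function depends only on $x_1$. We claim that
$$|\mathcal B(f,f')|\le o(1)\|f\|_X\|f'\|_X.$$
Consider averaging over the unit vectors of $\mathbb R^n$ that have inner product $t$ with a given one. By Laplace's formula, its eigenvalue on spherical harmonics of degree $j$ is $\mathbb E(t+i\sqrt{1-t^2}\,\zeta)^j$, where $\zeta$ is a coordinate of a uniform point of $S^{n-2}$. Its norm on mean-zero functions is therefore at most $|t|+1/(n-1)$.

In our coupling $R/\sqrt n\to\sqrt2$ in probability, so the cosine $t$ between $Y$ and $Y'$ tends to 0 in probability. On $\{R\ge2\}$, condition on $S,S',A,A',R$ and apply the operator bound. Then use Cauchy–Schwarz and the independence of the original pairs $(S,A)$ and $(S',A')$. The event $\{R<2\}$ contributes at most $C\,\mathbb P(R<2)^{1/2}\|f\|_X\|f'\|_X$, by conditioning on $S,S',R$. This proves the claim.

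Let $\mu(X)=(\int\rho e^{-ijx_1}d\nu_X)_{j=0,1,2}$. It lies in a fixed compact convex subset of the interior of the moment cone. By the standard theory of exponential families, there is a unique $m=e^h$ with these moments, where $h$ is a real trigonometric polynomial of degree at most 2. Moreover $h$ is a bounded Lipschitz function of $\mu(X)$. Matching the moments gives
$$e[\rho](X)=\big(F(m)-F_*\big)+\int\big(\rho\log(\rho/m)-\rho+m\big)d\nu_X+\tfrac12\mathcal B(\rho-m,\rho-m).$$
The last two terms together are comparable to $\|\rho-m\|_X^2$. The first is a nonnegative analytic function of $h\in\mathbb R^5$ that vanishes exactly on $\mathcal G$. By the Łojasiewicz inequality and Taylor's theorem, it lies between $c\operatorname{dist}(m,\mathcal G)^C$ and $C\operatorname{dist}(m,\mathcal G)^2$. Finally, $D_X(\rho)$ is comparable to $\|\rho-m\|_X+\operatorname{dist}(m,\mathcal G)$. ∎

Divide $\mathbb T$ into cubes of side $b$, indexed by $\mathcal Z=(\mathbb Z/M\mathbb Z)^d$. Write $Q\sim Q'$ for cubes that share a face. For a function $h$, let $h_Q$ be its average on $Q$. For $S\subset\mathcal Z$, let $h(S)=\sum_{Q\in S}h_Q$ and let $|S|$ be the number of cubes.

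Fix a Lipschitz function $\chi:\mathbb R\to[0,1]$ equal to 0 below $(2a_0+a_1)/3$ and to 1 above $(a_0+2a_1)/3$. For a profile $\rho$, write $e=e[\rho]$ and define the *phase* and the *excess* by
$$\sigma(X)=\chi\Big(\int\rho\,d\nu_X\Big),\qquad\omega=be .$$

**Lemma 5.** (a) For all $S\subset\mathcal Z$ and all $Q$,
$$\sum_{Q\sim Q'\text{ in }S}|\sigma_Q-\sigma_{Q'}|\le C\sqrt d\,\omega(S),\qquad\sigma_Q(1-\sigma_Q)\le Cd\,\omega_Q .$$
(b) There are $m^Q\in\mathcal G$, of type $i_Q$, such that the quantities $(|\rho-m^Q|^2)_Q$, $|\sigma_Q-i_Q|$ and $\|m^Q-m^{Q'}\|_\infty^2$ for $Q'\sim Q$ are all at most
$$\Delta_Q:=b^{-3/2}+b^C\Big(e_Q+\sum_{Q'\sim Q}e_{Q'}\Big).$$

*Proof.* (a) We have $e\ge c$ wherever the argument of $\chi$ is in the middle range. With (1), this gives $|\nabla\sigma|+\sigma(1-\sigma)\le Ce$. Integrate along coordinate lines and use $\sum_i|\partial_i\sigma|\le\sqrt d\,|\nabla\sigma|$.

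(b) The moments of a ground state do not depend on $X$, so (1) gives $|\nabla\mu(X)|\le CD_X$. Let $m^X$ be a nearest ground state at $X$. Its moments are within $CD_X$ of $\mu(X)$, and a ground state is a Lipschitz function of its moments. Choose $m^Q\in\mathcal G$ to minimise the average of $\|m^X-m^Q\|_\infty^2$ over $X\in Q$.

By Poincaré's inequality on the box $Q\cup Q'$, both $\|m^Q-m^{Q'}\|_\infty^2$ and the average of $\|\rho-m^Q\|_X^2$ over this box are at most
$$Cb^2\operatorname{avg}_{Q\cup Q'}D_X^2\le b^{-4}+b^C(e_Q+e_{Q'}).$$
Here we used $D_X^2\le b^{-7}+b^Ce(X)$. The bound on $\sigma_Q$ follows from $|\sigma(X)-i_Q|\le C\|\rho-m^Q\|_X^2$. For all but a fraction $Cd^4/b^2$ of $x\in Q$, the ball of radius $d$ about $x$ lies in $Q$ and its face-neighbours. So Fubini's theorem bounds $(|\rho-m^Q|^2)_Q$. ∎

## 4. The conditional Stein comparison

A *growth process* is an admissible configuration on $\mathbb T$, initially empty, that gains points during $t\in[0,1]$ with stochastic intensity $v_t(x)$ in some filtration. Let $I_t(x)$ indicate that $x+K$ contains no point born before $t$. Put $\varphi(v)=v\log(v/z)-v\ge-z$, and call $\iint\varphi(v)\,dx\,dt$ the *cost*.

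In the natural filtration, the relative entropy with respect to the Poisson process of rate $z$ is $\mathbb E\iint(\varphi(v)+z)$; see [16, Ch. 14]. By Jensen's inequality, a larger filtration can only increase this expression. The Gibbs variational principle therefore gives
$$-\log Z_{\mathbb T}\le\mathbb E\iint\varphi(v). \tag{2}$$
Equality holds for the Gibbs process $\Xi$ with independent uniform birth times, in its natural filtration. If a finite-valued variable $\mathcal P$ is revealed at time 0, the expected cost of $\Xi$ increases by the mutual information, which is at most $H(\mathcal P)$.

The GNZ equation for $\Xi$ reads
$$\mathbb E\sum_{(x,t)\in\Xi}h\big(x,t,\Xi\setminus\{(x,t)\}\big)=\mathbb E\iint h(x,t,\Xi)\,zI_1(x)\,dx\,dt .$$
Taking $h$ predictable shows that the stochastic intensity of $\Xi$ is the conditional void probability
$$u_t(x)=z\,\mathbb P\big(I_1(x)=1\mid\mathcal F_{t-}\big).$$
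This is a martingale in $t$, and $ze^{-z}I_t\le u_t\le zI_t$.

Fix $s=e^{-cd}$ with $\kappa\le s^7$. Points born before $s$ are *early*, and the others are *late*. Let $\xi$ be the early part of $\Xi$, and let $\mathbb E_s$ denote expectation given the history up to $s$. The *profile of $\Xi$* is
$$\rho=ze^{-Ku_s}.$$
After time $s$, we realise every growth process by accepting the points $(x,t,h)$ of a unit Poisson process that satisfy $0\le h\le v_t(x)$.

Given a profile $\rho$, put $r_t=\rho e^{tK\rho}$. Say that a growth process *follows $\rho$ with error $q$* if $\rho$ and $q$ are known at time $s$ and, for all $t\ge s$,
$$v_t\in\{0\}\cup[c,C],\qquad\mathbb E_s|v_t-r_tI_t|+1-I_s\le q\le C. \tag{3}$$

**Lemma 6.** The process $\Xi$ follows its profile with an error $q$ that is a translation-covariant function of $\xi$. If a random set $S\subset\mathcal Z$ is conditionally independent of the late points given $\xi$, then
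$$\mathbb E\,q(S)\le\delta\,\mathbb E|S|+b^{-2d/3}H(S).$$

*Proof. Comparison with Poisson.* If future points were Poisson with intensity $u_s$, the void probability at $x$ would be $I_te^{-(1-t)Ku_s}$. Apply the generator of $\Xi$ to this function. Since $I_t$ drops to zero at rate $Ku_t$, we get
$$u_t-zI_te^{-(1-t)Ku_s}=z\,\mathbb E\Big[\int_t^1I_{t'}e^{-(1-t')Ku_s}K(u_s-u_{t'})\,dt'\ \Big|\ \mathcal F_{t-}\Big]. \tag{4}$$
This is the analogue of the Stein identity of [1].

Put $\tilde u=u_1-u_s$ and
$$q_0(x)=s+\mathbb E_s|K\tilde u(x)|+\xi(x+K).$$
By the martingale property, the right side of (4) has $\mathbb E_s$-mean absolute value at most $zq_0$. Taking $t=s$ gives $|u_s-\rho|\le Cq_0$. Hence $ze^{-(1-t)Ku_s}=r_t+O(Kq_0)$, and (3) holds with $q=C\min(1,q_0+Kq_0)$.

*Concentration.* For deterministic $|f|\le1$, let $Y=\sum_{x\in\xi}f(x)-s\int fu_1$. Adding an early point at $x$ changes $Y$ by $f(x)+sK(fu_1)(x)$. For $0\le\theta\le1$, the GNZ equation gives
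$$\frac d{d\theta}\mathbb Ee^{\theta Y}=s\,\mathbb E\Big[e^{\theta Y}\!\int fu_1\big(e^{\theta(f+sK(fu_1))}-1\big)\Big]\le Cs\|f\|_2^2\,\mathbb Ee^{\theta Y}.$$
Thus
$$\log\mathbb Ee^Y\le Cs\|f\|_2^2. \tag{5}$$
Now $s\int f\tilde u=\mathbb E_sY-Y$. Jensen and Cauchy–Schwarz give
$$\log\mathbb E\exp\Big(\int f\tilde u\Big)\le C\|f\|_2^2/s \tag{6}$$
for $|f|\le s/2$. This extends to all $f\in L^2$, because the set $\{|f|>s/2\}$ contributes at most $2z\|f\|_2^2/s$ to the integral.

*Random regions.* First let $\Lambda$ be the $d$-neighbourhood of a fixed union of cubes. Its own $d$-neighbourhood $\Lambda'$ has at most twice the volume of that union. The fourth powers of the singular values of $1_\Lambda K$ sum to
$$\int_\Lambda\int_\Lambda 1_K^{*2}(x-x')^2\le\kappa\operatorname{vol}\Lambda .$$
So the projection $\Pi$ onto right singular vectors with singular value above $s$ has rank at most $s^3\operatorname{vol}\Lambda$, and
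$$\|1_\Lambda K\tilde u\|_2^2\le s^2z^2\operatorname{vol}\Lambda'+\|\Pi\tilde u\|_2^2 .$$
Averaging (6) over Gaussian $f$ in the range of $\Pi$ gives $\log\mathbb E\exp(cs\|\Pi\tilde u\|_2^2)\le s^3\operatorname{vol}\Lambda$.

If $\mathbb Ee^{Y_a}\le1$ for each value $a$ of a random variable $S$, then $\mathbb EY_S\le H(S)$. This follows from Jensen's inequality and $\mathbb E\sum_a\mathbb P(S=a)e^{Y_a}\le1$. Apply it to the last bound, and to (5) with $f=1_{\Lambda'}$. For $\Lambda$ built from the random set $S$, we obtain
$$\mathbb E\|1_\Lambda K\tilde u\|_2^2\le Cs^2\,\mathbb E\operatorname{vol}\Lambda+CH(S)/s,\qquad\mathbb E\,\xi(\Lambda')\le Cs\,\mathbb E\operatorname{vol}\Lambda+H(S).$$
Using $|a|\le s+a^2/s$ and the conditional independence,
$$\mathbb E\int_\Lambda q_0\le Cs\,\mathbb E\operatorname{vol}\Lambda+CH(S)/s^2.$$
Divide by the volume of a cube, which is at least $(b/C)^d$. ∎

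Let $T=e^{C(K-1)}$, a symmetric Markov operator. It moves a point farther than $b$ with probability at most $\delta$. So if $S^+$ is the $\ell^\infty$-neighbourhood of $S$ of radius 1 in $\mathcal Z$, then
$$(Tq)(S)\le q(S^+)+\delta|S|. \tag{7}$$

**Lemma 7.** The greedy process with intensity $r_tI_t$ on $[0,1]$ has expected cost density $f_z[\rho]+O(\delta)$. Any process that follows $\rho$ with error $q$ satisfies, pointwise,
$$\Big|\mathbb E_s\int_s^1\varphi(v_t)\,dt-f_z[\rho]\Big|\le\delta+CTq .$$

*Proof.* The greedy process examines Poisson candidates of intensity $r_t$. Call the candidates in $(x+K)\times[0,t)$ the children of $(x,t)$. Explore the descendants of $(x,t)$, and couple them with a branching process in which all offspring sets are independent.

The coupling fails only if two vertices at tree distance $j\ge2$ differ by an element of $K$. The tree is dominated by a constant-rate Yule tree with independent uniform displacements. In that tree each such pair fails with probability $1_K^{*(j+1)}(0)$, and the size has bounded second moment. So the failure probability is at most $C\kappa$.

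On the tree, the probability $P_t(x)$ that no child is accepted solves $P_t=\exp(-\int_0^tK(r_{t'}P_{t'})\,dt')$, by the Poisson generating functional. The unique solution is $e^{-tK\rho}$. The expected cost density is therefore
$$\int_0^1e^{-tK\rho}\varphi(r_t)\,dt+O(\kappa)=f_z[\rho]+O(\kappa).$$

For the second claim, drive both processes by the same Poisson points after $s$. Let $\gamma_t$ be the $\mathbb E_s$-mean absolute difference of their intensities. By (3),
$$\gamma_t\le C(q+s)+C\int_s^tK\gamma_{t'}\,dt'.$$
Hence $\gamma_t\le C(Tq+s)$. Finally, $\varphi$ is Lipschitz on $\{0\}\cup[c,C]$. ∎

Put $F_M=-\log Z_{\mathbb T}/\operatorname{vol}\mathbb T$. Apply (2) and the last two lemmas to $\Xi$ and to the greedy processes for $m_0$ and $m_1$. With $\rho$ the profile of $\Xi$,
$$F_M=\mathbb E(f_z[\rho])_Q+O(\delta),\qquad F_M\le F_*-a_i\log(z/z_c)+\delta\quad(i=0,1). \tag{8}$$
In particular $F_M\ge F_*-\delta$ at $z_c$, by Lemma 4.

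The function $-F_M$ is convex in $\log z$, and its derivative is the mean density. By (8), this density is at most $a_0+o(1)$ at $\log(z/z_c)=-\sqrt\delta$ and at least $a_1-o(1)$ at $\log(z/z_c)=\sqrt\delta$. **From now on, fix $z=z_M$ between these values so that the mean density is $(a_0+a_1)/2$.** Then
$$|z-z_c|\le\delta,\qquad F_M\le F_*+\delta,\qquad\mathbb E\,\omega_Q\le\delta. \tag{9}$$

Let $\mathcal D=|\Xi|/\operatorname{vol}\mathbb T$, and let $\bar\sigma$ be the spatial average of $\sigma$. We have $\mathbb E_s|\Xi|=|\xi|+(1-s)\int u_s$ and $\mathbb E|u_s-\rho|\le\delta$. Also $\int\rho\,d\nu_X=a_0+(a_1-a_0)\sigma(X)+O(D_X)$. Therefore
$$\mathbb E\big|\mathbb E_s\mathcal D-a_0-(a_1-a_0)\bar\sigma\big|\le\delta,\qquad\mathbb E\sigma_Q=\tfrac12+O(\delta). \tag{10}$$
It remains to show that $\bar\sigma$ is usually close to 0 or 1.

## 5. Splicing independent copies

Call a random partition $\mathcal P=(U,R_0,R_1)$ of $\mathcal Z$ *allowed* if it is conditionally independent of the late points given $\xi$, and the law of $(\xi,\mathcal P)$ is invariant under lattice translations.

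Let $\mathcal L_j$ be the set of cubes whose $\ell^\infty$-ball of radius $j$ in $\mathcal Z$ meets more than one part. Put $\mathcal L=\mathcal L_3$ and
$$\operatorname{cut}=\sum_{i=0,1}\ \sum_{Q\in R_i,\ Q'\notin R_i,\ Q\sim Q'}|\sigma_Q-i| .$$

**Proposition 8.** Let $\mathcal P$ be allowed. Suppose that $\mathbb P(Q\in R_i)\ge1/4$ and $\mathbb E[|\sigma_Q-i|;Q\in R_i]\le1/b$ for $i=0,1$. Then
$$\mathbb E\,\omega(U)\le\mathbb E\big[C\operatorname{cut}+b^{-1/5}|\mathcal L|+b^C\omega(\mathcal L)+\delta|U|\big]+b^{-d/2}H(\mathcal P).$$

*Proof.* Reveal $\mathcal P$ at time 0. This changes the intensity of $\Xi$ only before time $s$; call the new intensity $u^{\mathcal P}$. Define the corrected cost density
$$\mathsf c=\int_0^s\varphi(u_t^{\mathcal P})\,dt+\mathbb E_s\int_s^1\varphi(u_t)\,dt+\big(F_*+e[\rho]-f_{z_c}[\rho]\big). \tag{11}$$
The last bracket integrates to zero. So by Lemma 7 and (9),
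$$\mathbb E\,\mathsf c(\mathcal Z)\le F_MM^d+b^{-2d/3}H(\mathcal P),\qquad\mathsf c_Q\ge F_M+e_Q-\delta-C(Tq)_Q. \tag{12}$$
We shall prove, for $i=0,1$, that
$$F_M\,\mathbb E|R_i|\le\mathbb E\,\mathsf c(R_i)+C\,\mathbb E\big[b^{-1}\operatorname{cut}+b^{-5/4}|\mathcal L|+b^Ce(\mathcal L)+q(\mathcal L)\big]. \tag{13}$$
Subtracting both from the first inequality of (12) bounds $\mathbb E[\mathsf c(U)-F_M|U|]$ from above. The second inequality of (12) bounds it from below. The proposition then follows from (7) and Lemma 6 with $S=U\cup\mathcal L$, after multiplying by $b$.

**Construction.** Fix $i$, and take independent copies $(\xi^j,\mathcal P^j)$, $j\ge1$. The *owner* $j(Q)$ of a cube is the least $j$ with $Q\in R_i^j$. The *seam* $\Sigma$ is the union of the faces between cubes with different owners. Put
$$\ell=b^{1/3},\qquad\psi(x)=\min\big(1,\operatorname{dist}(x,\Sigma)/\ell\big).$$
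The *core* is the set $\{\operatorname{dist}(x,\Sigma)\ge2\ell\}$.

On each cube, take its owner's ground state from Lemma 5, written $m^Q=m_{i_Q}(\cdot-\theta_Q)$ with $0\le\theta_Q<2\pi$. For $x\in Q$ and $j=j(Q)$, define
$$\tilde\rho(x)=m_{i_Q}\big(x_1-\psi(x)\theta_Q\big),\qquad\rho'(x)=\begin{cases}\tilde\rho(x)&\text{if }\psi(x)<1,\\ \rho^j(x)&\text{if }\psi(x)=1.\end{cases}$$
Thus the rotations on both sides of a seam are brought gradually to zero.

Build a new growth process as follows. Reveal all the partitions at time 0. Before time $s$, keep exactly the early points that lie in the core and come from the owner of their cube. After time $s$, drive all the copies and the new process by one Poisson process. At a point $x$ with owner $j$, use the intensity
$$v_t(x)=\begin{cases}u_t^j(x)&\text{if $x$ is in the core and }I_t^j(x)=I_t'(x)=1,\\ r_t'(x)I_t'(x)&\text{otherwise.}\end{cases}$$
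Primes refer to the new process and to $\rho'$.

The new process is admissible. In the core we have $r_t'=r_t^j$. Every kept early point in $x+K$ comes from the owner of $x$. Hence the process follows $\rho'$ with error $q'$, where $q'=q^{j(Q)}$ on $Q$. Define $\mathsf c'$ as in (11), using the new intensity and $\rho'$. By (2),
$$F_MM^d\le\mathbb E\,\mathsf c'(\mathcal Z). \tag{14}$$

**Cost away from seams.** Let $\mathcal M_a$ be the set of cubes whose $\ell^\infty$-ball of radius $a$ has more than one owner. Outside $\mathcal M_1$, the early costs and the correction terms of $\mathsf c'$ and $\mathsf c^j$ agree.

In the core, the late intensities agree wherever $I_t'=I_t^j$. So a disagreement at $x$ outside $\mathcal M_1$ requires a time-ordered chain of at least $b/2d$ Poisson candidates, with steps in $K$, joining $x$ to the $(2\ell+d)$-neighbourhood of $\Sigma$. The expected total contribution of these cubes is at most
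$$C|\mathcal M_1|\sum_{a\ge b/2d}C^a/a!\le\delta|\mathcal M_1|.$$

**Cost near seams.** Dropping early points raises the cost density by at most $zs$. So for $Q\in\mathcal M_1$ with owner $j$, Lemma 7 gives
$$\mathsf c'_Q-\mathsf c_Q^j\le e[\rho']_Q+\delta+C(Tq')_Q+C(Tq^j)_Q .$$
By Lemma 4,
$$e[\rho'](X)\le C\|\rho'-\tilde\rho\|_X^2+CD_X(\tilde\rho)^2.$$
The first term contributes at most $C\sum_{Q\in\mathcal M_2}\Delta_Q^{j(Q)}$ in total.

For the second term, a fraction at most $C(d\ell/b)^2$ of the points $X\in Q$ have two or more coordinates within $2\ell$ of grid hyperplanes. If no coordinate is that close, then $D_X(\tilde\rho)=0$. Otherwise $X$ is within $2\ell$ of exactly one face, shared with some $Q'$.

- If this face is not a seam, then $D_X(\tilde\rho)^2\le\Delta_Q^j$.
- If it is a seam, then $D_X(\tilde\rho)^2\le C(d/\ell)^2+C\,1\{i_Q\ne i_{Q'}\}\,\nu_X(Q')$.

The average of $\nu_X(Q')$ over $Q$ is at most $C/b$, because the coordinates of $W$ have bounded first moments. Also $(d\ell/b)^2+(d\ell/b)(d/\ell)^2=o(b^{-5/4})$.

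Put $\gamma_Q=b^{-5/4}+\Delta_Q+q_Q+(Tq)_Q$, and let $\mathcal N$ count the seam faces with unequal types. Using (7), we have shown that
$$\mathsf c'(\mathcal Z)\le\sum_Q\mathsf c_Q^{j(Q)}+C\sum_{Q\in\mathcal M_2}\gamma_Q^{j(Q)}+C\mathcal N/b. \tag{15}$$

**Expectations.** Let $\vartheta=\mathbb P(Q\in R_i)\ge1/4$. The first sum in (15) has mean $\vartheta^{-1}\mathbb E\,\mathsf c(R_i)$.

If $Q\in\mathcal M_2$ has owner $j$, then $Q\in\mathcal L_2^{j'}$ for some $j'\le j$. By independence, the second sum has mean at most
$$\vartheta^{-1}\mathbb E\,\gamma(\mathcal L_2)+\vartheta^{-2}\,\mathbb E|\mathcal L_2|\;\mathbb E\gamma_Q .$$
Here $\mathbb E\gamma_Q\le2b^{-5/4}$, by (9) and Lemma 6. Also $\gamma(\mathcal L_2)\le2b^{-5/4}|\mathcal L|+b^Ce(\mathcal L)+2q(\mathcal L)$.

At a seam face with $j(Q)<j(Q')$, the pair $Q,Q'$ is a boundary edge of $R_i^{j(Q)}$. The owner of $Q'$ is then an independent copy conditioned on $Q'\in R_i$. Unequal types require $i_Q\ne i$ or $i_{Q'}\ne i$, and $|i_Q-i|\le|\sigma_Q-i|+\Delta_Q$. Hence
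$$\mathbb E\,\mathcal N\le C\,\mathbb E\big[\operatorname{cut}+d\,\Delta(\mathcal L_2)+d|\mathcal L|/b\big].$$
Insert these estimates into (14) and (15), and multiply by $\vartheta$. This proves (13). ∎

## 6. Choosing where to cut

We need a set $U$ around the large interfaces whose excess dominates the error terms in Proposition 8. In high dimension, a fixed thickening can increase volume exponentially. We therefore choose $U$ by optimisation.

This section is deterministic and uses only Lemma 5(a) and $0\le\omega\le Cb$. Distances and diameters in $\mathcal Z$ are $\ell^\infty$, and $\operatorname{Per}$ counts boundary edges.

Let $\tau\subset\mathcal Z$ minimise
$$\operatorname{Per}(\tau)+L^{-1}\sum_Q|1_\tau(Q)-\sigma_Q| .$$
The *wall* of a set consists of the endpoints of its boundary edges. Consider the connected components of the $d^3L$-neighbourhood of the wall of $\tau$. For $0\le k\le\sqrt M$, let $N_k$ be the union of the components of diameter at least $k$.

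In each remaining component, the boundary edges of $\tau$ meet every elementary square an even number of times. They therefore bound a subset of the component's bounding box. This subset is disjoint from $N_k$, since a component of $N_k$ neither crosses those edges nor fits in that box.

Taking the symmetric difference of $\tau$ with all these subsets gives a set $\tau_k$ with three properties:

- its boundary edges are those of $\tau$ in $N_k$;
- it agrees with $\tau$ on $N_k$;
- it differs from $\tau$ only in the bounding boxes of components of diameter less than $k$.

**Lemma 9.** There is $U\subset N_k$, containing the wall of $\tau_k$, such that the partition with $R_1=\tau_k\setminus U$ and $R_0=\tau_k^c\setminus U$ satisfies
$$\operatorname{cut}\le Cd^{-1/10}\omega(U),\qquad|\mathcal L|\le e^{Cd^{4/5}}\omega(U),\qquad\omega(\mathcal L)\le L^{-1/2}\omega(U),$$
$$|U|\le L^2\omega(U),\qquad|N_k|\le d^{Cd}L\,\omega(U).$$

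*Proof.* Put $P=\operatorname{Per}(\tau_k)$. If $P=0$, take $U=\varnothing$. Otherwise let $w=|\sigma-1_{\tau_k}|$ and $A=\{Q:w_Q\ge1/2\}$. Below, $B$ is an integer box containing 0, and $\|B\|\le d^2L$ is the largest $\ell^\infty$-norm of its elements.

**Step 1: growth of thickenings.** Suppose that $\operatorname{Per}(E)\le\operatorname{Per}(E\setminus E')+\lambda|E'|$ for all $E'\subset E$. Submodularity gives $\operatorname{Per}(E\cup S)\le\operatorname{Per}(S)+\lambda|E\setminus S|$ for every $S$. Adding translates of $E$ one at a time yields
$$\operatorname{Per}(E+B)\le\operatorname{Per}(E)+\lambda|(E+B)\setminus E|. \tag{16}$$
This uses only sets $E'$ within distance $\|B\|$ of the wall of $E$. So by the minimality of $\tau$, it applies to $\tau_k$ and $\tau_k^c$ with $\lambda=1/L$. For $W_B=(\tau_k+B)\cap(\tau_k^c+B)$ we obtain
$$\operatorname{Per}(W_B)\le\operatorname{Per}(\tau_k+B)+\operatorname{Per}(\tau_k^c+B)\le2P+|W_B|/L. \tag{17}$$
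Extending one face of $B$ by one layer therefore multiplies $|W_B|+2LP$ by at most $1+1/L$. So the cube $B$ of radius $\lfloor L/d\rfloor$ has $|W_B|\le CLP$. This set contains every site within $L/d-2$ of the wall. A covering argument now gives
$$|N_k|\le d^{Cd}LP. \tag{18}$$

**Step 2: an isoperimetric optimiser.** For $E\subset N_k$, put
$$\alpha(E)=|E\cap A|+LP,\qquad\pi(E)=\operatorname{Per}(E)+|E|/L+P .$$
Let $\varrho(E)$ be the greatest distance from a site of $E$ to the wall of $\tau_k$, with $\varrho(\varnothing)=0$. Set $\theta=d^{-1/5}$, and choose $E$ to maximise
$$(1+\theta)\log\alpha(E)-\log\pi(E)-\varrho(E)/(d^2L).$$
Write $\alpha=\alpha(E)$ and $\lambda=\pi(E)/\alpha\ge1/L$. Comparison with $\varnothing$, using (18), gives
$$\log(L\lambda)+\varrho(E)/(d^2L)\le Cd^{4/5}\log d .$$
So $\lambda\le L^{-9/10}$ and $\varrho(E)\le d^3L/2$.

Comparison with subsets gives $\pi(E\setminus E')\ge\pi(E)(1-2|E'|/\alpha)$. Hence (16) holds for $E$ with constant $2\lambda$. Maximality also gives
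$$\pi(E')\ge e^{-1}\lambda\,\alpha(E')\big(\alpha(E')/\alpha\big)^\theta\qquad\text{whenever }\varrho(E')\le\varrho(E)+d^2L. \tag{19}$$

**Step 3: choosing the thickening.** For $B\supset[-1,1]^d$, put
$$U_B=(E+B)\cup W_B,\qquad V_B=\alpha+|U_B\setminus E|.$$
By (16) and (17), $\operatorname{Per}(U_B)\le3\lambda V_B$. Extending $B$ by one layer in a signed coordinate direction $v$ replaces $U_B$ by $U_B\cup(U_B+v)$. It therefore multiplies $V_B$ by at most $1+3\lambda$. Also $|U_B|\le2L\lambda V_B$.

For $B\supset[-4,4]^d$, define $U_B^\pm$ by moving every face of $B$ out or in by three layers. Set $\epsilon=d^{-3/5}$, and choose such a $B$ to maximise
$$\Phi(B)=-\frac1\theta\Big(\frac{\alpha(U_B)}\alpha\Big)^{-\theta}-\epsilon\Big(\log V_B+\frac{\lambda\|B\|}d\Big)+\frac1d\log\big(\lambda\alpha+\omega(U_B^-)\big).$$
We now drop the subscript $B$. The set $U$ contains the wall, and $\mathcal L\subset U^+\setminus U^-$.

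The smallest permitted box has $V\le2\alpha$. Every permitted box has $\lambda\alpha+\omega(U^-)\le L^2\lambda V$. Comparison with the smallest box therefore gives
$$\log(V/\alpha)+\lambda\|B\|/d\le C/(\theta\epsilon)=Cd^{4/5}. \tag{20}$$
In particular $\|B\|\le Cd^{9/5}L$. So the enlargements below are permitted, and $U^+\subset N_k$. Put
$$Y=\lambda\,\alpha(U)\big(\alpha(U)/\alpha\big)^\theta\ge\lambda\alpha\ge P .$$

First extend all faces of $B$ by six layers. This raises $\log V$ by at most $36d\lambda$ and replaces $U^-$ by $U^+$. Maximality gives
$$\omega(U^+\setminus U^-)\le Cd^2\lambda\big(Y+\omega(U)\big). \tag{21}$$

Next extend a single face by one layer. Suppose this raises $\alpha(U)$ by $a$. Then $a\le3\lambda V\le\alpha$, so the first term of $\Phi$ increases by at least $\lambda a/(4Y)$. Sum over the $2d$ faces. The numbers $a$ add up to the number of edges from $U$ to $A\setminus U$, and the increments of $V$ add up to $\operatorname{Per}(U)\le3\lambda V$. By maximality, there are at most $20\epsilon Y$ edges from $U$ to $A\setminus U$.

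Outside $A$ we have $w_Q\le2\sigma_Q(1-\sigma_Q)\le Cd\,\omega_Q$. Consequently
$$\operatorname{cut}\le20\epsilon Y+Cd^2\omega(U^+\setminus U^-). \tag{22}$$

**Step 4: bounding $Y$.** Put $\Theta=\operatorname{cut}+\sqrt d\,\omega(U^+)$. Replace $\tau$ on $U$ by $\{\sigma>t\}$, with $t$ uniform in $(0,1)$. By Lemma 5(a), the expected number of boundary edges meeting $U$ is at most $C\Theta$. At each site of $U$, the expected deviation from $\sigma$ is $2\sigma(1-\sigma)$. The minimality of $\tau$ therefore gives
$$P+w(U)/L\le C\Theta .$$

Now let $E'=U\cap\{w>t\}$, with $t$ uniform in $(1/4,1/2)$. Its expected perimeter is at most $C(\Theta+P)$. We always have $|E'|\le4w(U)$ and $\alpha(E')=\alpha(U)$. So some $t$ gives $\pi(E')\le C\Theta$, and (19) yields $Y\le C\Theta$.

Insert (21) and (22), and absorb the terms that are $o(Y)$. This gives
$$Y\le C\sqrt d\,\omega(U).$$
The bounds on $\operatorname{cut}$ and $\omega(\mathcal L)$ now follow from (21) and (22). Those on $|\mathcal L|\le Cd\lambda V$ and $|U|\le2L\lambda V$ follow from (20). The bound on $|N_k|$ follows from (18). ∎

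## 7. Proof of Theorem 1

Apply Section 6 to the profile of $\Xi$. Break all ties uniformly with independent randomness, and use the same $\tau$ for every $k$. The resulting partitions $\mathcal P_k$ are allowed.

Compare $\tau$ with a uniformly random level set of $\sigma$. By Lemma 5(a), Lemma 9 and (9),
$$\mathbb E|1_\tau(Q)-\sigma_Q|\le\delta,\qquad\mathbb P(Q\in U)\le\delta. \tag{23}$$

Let $\eta_0=\exp(-d^{3/2})$. We prove by induction that
$$\mathbb E|N_k|\le\eta_0\big(M^de^{-k}+1\big)\qquad(0\le k\le\sqrt M). \tag{24}$$
Assume this for all smaller indices. A component of diameter $j$ has a bounding box with at most $(j+1)^d$ sites. Hence
$$\mathbb E|\tau_k\triangle\tau|\le\sum_{j<k}(j+1)^d\,\mathbb E|N_j|\le\eta_0\big(d^{Cd}M^d+k^{d+1}\big)\le e^{-d}M^d. \tag{25}$$
Together with (10) and (23), this verifies the hypotheses of Proposition 8, uniformly in $k$.

By Lemma 9 and the choice of $b$ and $L$, each of the four terms in brackets in Proposition 8 is $o(1)\,\omega(U)$. Therefore $\mathbb E\,\omega(U)\le2b^{-d/2}H(\mathcal P_k)$, and
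$$\mathbb E|N_k|\le d^{Cd}L\,b^{-d/2}H(\mathcal P_k). \tag{26}$$

The partition is determined by $N_k$, by the restrictions of $U$ and $\tau_k$ to $N_k$, and by one further bit. So
$$H(\mathcal P_k)\le H(N_k)+2\,\mathbb E|N_k|+1.$$
There are at most $M^d(2ed)^j$ connected sets of $j$ sites, and each component of $N_k$ has more than $k$ sites. Gibbs' inequality with weights $e^{-d|N|}$ gives
$$H(N_k)\le d\,\mathbb E|N_k|+M^d\sum_{j>k}(2ed)^je^{-dj}\le d\,\mathbb E|N_k|+M^de^{-k}.$$
Since $b^{-d/2}\le\exp(-d^{11/6}/2)$, substituting into (26) proves (24).

Now fix $d$, let $M$ be large, and take $k=\lfloor\sqrt M\rfloor$. By (24), with probability at least $1-2\eta_0$ the set $N_k$ is empty, and then $\tau_k$ is $\varnothing$ or $\mathcal Z$. By (23) and (25), $\mathbb E\min(\bar\sigma,1-\bar\sigma)\le\delta$. Since $\mathbb E\mathcal D=(a_0+a_1)/2$, estimate (10) and Jensen's inequality give
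$$\mathbb E|\mathcal D-\mathbb E\mathcal D|\ge\tfrac12(a_1-a_0)-\delta. \tag{27}$$

Let $M\to\infty$ along a subsequence on which $z_M\to z_*$. Then $|z_*-z_c|\le\delta$. The functions $-F_M$ converge locally uniformly to $p$. By Chernoff's bound, $\mathcal D$ therefore lies in any fixed neighbourhood of $[p'_-(z_*),p'_+(z_*)]$ with probability tending to 1. Also $0\le\mathcal D\le2^d$.

A variable confined to an interval has mean absolute deviation at most half the length of that interval. So (27) implies
$$p'_+(z_*)-p'_-(z_*)\ge a_1-a_0-2\delta .$$
Theorem 1 follows with $c_0=(a_1-a_0)/2$. ∎
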